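\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ss}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\G}[1]{\langle #1\rangle}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Constraint maps, the parabolic case]{Constraint maps with free boundaries:\\ the parabolic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the gradient flow of the Dirichlet energy for maps that must avoid a uniformly convex obstacle. For energy minimizers, singularities are known to stay away from the free boundary. We ask whether the same holds for the flow.

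Our first result is that it does, in every dimension, under a Type~I bound: singularities then lie in the interior of the coincidence set, and the gradient is universally bounded near the non-coincidence set.

Our second result is that in general it does not, and that the failure is stable. For maps from the plane to the exterior of a ball in $\R^3$, we find an open set of initial data, with no symmetry, for which the flow blows up in finite time and the coincidence set collapses to the singular point. The collapse follows the melting law of the planar Stefan problem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M\subset\R^m$, $m\ge2$, be the complement of a compact convex body, the \emph{obstacle}, whose boundary is smooth and has positive principal curvatures. Write $\rho$ for the signed distance to $\p M$, positive in $M$, and $\nu=\nabla\rho$. The gradient flow of the Dirichlet energy among maps $\R^n\to\overline M$ is
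\begin{equation}\label{eq:flow}
u_t-\Delta u=\Hess\rho_u(Du,Du)\,\nu_u\,\chi_{u^{-1}(\p M)} .
\end{equation}
By a \emph{constraint flow} we mean a continuous weak solution of \eqref{eq:flow}, defined on $\R^n$ times an interval and with values in $\overline M$, such that $u$ and $Du$ are bounded on compact time intervals. Each bounded Lipschitz initial map generates a unique constraint flow on a maximal interval $[0,T)$; see Lemma~\ref{lem:exist}.

Off the \emph{coincidence set}
\[
\Lambda(t):=\{x\in\R^n: u(x,t)\in\p M\}
\]
the map solves the heat equation. In its interior, the map solves the harmonic map flow into $\p M$. So there is a free boundary $\p\Lambda(t)$, and there can also be blow-up. If $T<\infty$, we call $x_0$ \emph{singular} when $Du$ is unbounded in every neighborhood of $(x_0,T)$.

The question we address is: \emph{Can a singularity of the flow form on the free boundary?} For minimizers the answer is no, by work of Figalli, Guerra, Kim and Shahgholian \cite{FGKS1,FGKS2}. We show that for the flow the answer is no for Type~I blow-up, and yes for bubbling.

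\subsection{A short overview of the literature}

Partial regularity of minimizing constraint maps is due to Duzaar and Fuchs \cite{D,DF}, and their free boundaries were studied in \cite{FKS}. That singularities avoid the free boundary was first proved in \cite{FGKS1}, for the Alt--Caffarelli energy. The Dirichlet energy was treated in \cite{FGKS2}, through a quantitative unique continuation estimate. More recent work, such as \cite{DLLM,L,Z}, also concerns minimizers. For the flow, Chen and Musina \cite{CM} constructed global weak solutions. We know of no earlier result on the position of its singularities relative to the free boundary.

Much more is known about the harmonic map flow, which is the case $\rho\circ u\equiv0$. Type~I singularities with values in spheres exist for $3\le n\le6$ \cite{Fan}. For $n=2$ and target $\Ss^2$, finite time bubbling was found in \cite{CDY}, and solutions concentrating at scale $(T-t)/|\log(T-t)|^2$ were constructed in \cite{RS,DPW}. For almost holomorphic data the map at the blow-up time is H\"older continuous \cite{SW}. Topping \cite{T2} forced finite time blow-up in a warped product target by means of necks, which cannot survive at infinite time \cite{QT}. Our proof that $T<\infty$ uses this principle.

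On the free boundary side, a disc of ice in the radial planar Stefan problem can melt with radius $\sqrt{T-t}\,\exp(-(1+o(1))\sqrt{|\log(T-t)|/2})$ \cite{HV,HR}. This law will reappear below.

\subsection{Main results}

We begin with an a priori estimate under the Type~I assumption
\begin{equation}\label{eq:typeI}
\rho\circ u\le K,\qquad \sqrt{-t}\,|Du|\le K .
\end{equation}

\begin{thm}\label{thm:I}
For every $K$ there is $r_*>0$, depending only on $n$, $M$ and $K$, with the following property. If $u$ is a constraint flow on $(-1,0)$ satisfying \eqref{eq:typeI}, and $u(x,t)\in M$ with $t>-\frac12$, then
\[
|Du|\le 1/r_*\quad\text{in }B_{r_*}(x)\times(t-r_*^2,t).
\]
\end{thm}

Applying this along a sequence of non-coincidence points that tends to $(x_0,T)$, we obtain:

\begin{cor}\label{cor:I}
Let $u$ be a constraint flow on $[0,T)$ with $\sqrt{T-t}\,|Du|$ bounded. If $x_0$ is singular, then $u$ maps $B_r(x_0)\times(T-r^2,T)$ into $\p M$ for some $r>0$.
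\end{cor}

Without the Type~I bound, the coincidence set may shrink to the singular point.

\begin{thm}\label{thm:II}
Let $n=2$ and $M=\{y\in\R^3:|y|>1\}$. There is $\kappa>0$ with the following property. Let $p\in\R^3$, $|p|=1+h$, $0<h\le\kappa$. Let $u_0\in p+W^{1,2}(\R^2;\R^3)$ be such that $u_0/|u_0|$ has degree one and
\begin{equation}\label{eq:data}
1\le|u_0|\le2,\quad |Du_0|\le4,\quad \big\||u_0|-|p|\big\|_{L^2}\le1,\quad \frac12\int|Du_0|^2\le4\pi+\kappa h^2 .
\end{equation}
Then $T<\infty$, there is exactly one singular point $x_0$, and the following hold, with $\tau=T-t$.
\begin{enumerate}[(i)]
\item The limit $u(\cdot,T)$ exists in $C^1_{\rm loc}(\R^2\setminus\{x_0\})$, satisfies $|u(x,T)|>1$ for all $x\ne x_0$, and
\[
|u(x,T)|-1=\exp\Big(-(2+o(1))\sqrt{\big|\log|x-x_0|\big|}\Big)\quad\text{as }x\to x_0 .
\]
\item As $t\to T$, the set $\Lambda(t)$ is contained in a disc centered at $x_0$ of radius
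\[
\sqrt\tau\,\exp\Big(-(1+o(1))\sqrt{|\log\tau|/2}\Big).
\]
\item As $|\log\tau|\to\infty$ along a set of density one,
$|\Lambda(t)|=\tau\exp\big(-(1+o(1))\sqrt{2|\log\tau|}\big)$.
\end{enumerate}
In particular, $(x_0,T)$ is a limit of free boundary points, and $Du$ is unbounded on the non-coincidence set.
\end{thm}

\begin{rem}
For small $h$ the hypotheses hold on an open set of data. Take the degree one inverse stereographic projection and modify it to be constant outside a very large disc, at an arbitrarily small cost in energy. Multiply it by $1+w_0$, where $w_0=0$ for $|x|\le h^{-3/4}$, $w_0=h$ for $|x|\ge h^{-7/8}$, and $w_0$ is affine in $\log|x|$ in between. The energy is $4\pi+O(h^2/|\log h|)$, and $\|w_0-h\|_{L^2}=O(h^{1/8})$. Hence every $\overline M$-valued perturbation that is small in $W^{1,2}\cap W^{1,\infty}$ is admissible.
\end{rem}

\begin{rem}
By adding variables, we see that the Type~I bound cannot be dropped from Corollary~\ref{cor:I} for any $n\ge2$ and $m\ge3$. We do not prove the lower bound in (iii) at all times, nor Theorem~\ref{thm:II} for obstacles other than the ball.
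\end{rem}

\subsection{Idea of the proofs}

We build on the key idea of \cite{FGKS1}, which is to study the distance part $w=\rho\circ u$ on its own. It is a subsolution, and it vanishes in blow-up limits at singular points. Unique continuation then makes $\{w>0\}$ thin, and a subsolution with thin support decays faster than any power.

\subsubsection{Theorem \ref{thm:I}}
As in \cite{FGKS2}, we rescale a non-coincidence point to its scale of regularity. The limit is a nonconstant ancient flow on which $w=0$. A parabolic difficulty now appears: this flow could become locally constant exactly at its final time. We exclude this by a second blow-up, chosen to be regular in a half-space, where backward uniqueness applies. We then run the decay argument of \cite{FGKS1} at every smaller scale. It shows that $w$ decays faster than the squared oscillation of the map, and hence vanishes at the chosen point.

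\subsubsection{Theorem \ref{thm:II}}
Here the force acting on $w$ is concentrated near a bubble much smaller than $\sqrt\tau$, so $\{w>0\}$ need not be thin. Let $H$ be the mean of $w$ at scale $\sqrt\tau$, and $s=|\log\tau|$. Heuristically, the bubble has size $\sqrt\tau H$ and holds the map on the obstacle in a disc of radius $\sqrt{\tau H}$. The capacity of this disc gives $dH/ds\approx-H/\log(1/H)$, that is, $H\approx\exp(-\sqrt{2s})$.

To prove this we bound the energy that the bubble does not account for in terms of $w$ alone. The tool is a Gaussian \L ojasiewicz inequality. Inequalities of this type are used for the harmonic map flow in \cite{W,RWW}, and the use of the antiholomorphic energy comes from \cite{T1,SW}. A neck estimate in the spirit of \cite{DT,QT} gives the matching bound in the other direction.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects basic facts, two of which are proved in the Appendix. Sections~\ref{sec:ancient}--\ref{sec:reg} prove Theorem~\ref{thm:I}. Sections~\ref{sec:static}--\ref{sec:collapse} prove Theorem~\ref{thm:II}.

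\subsection{Notation}
We write $w=\rho\circ u$ for the distance part of the map under discussion, $e_u=\frac12|Du|^2$, $Q_r(x,t)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$. Given a \emph{center} $(x_0,T_0)$ and $t<T_0$, we set
\[
\tau=T_0-t,\qquad \Gamma=\exp\Big(-\frac{|x-x_0|^2}{4\tau}\Big),\qquad \G{\varphi}=(4\pi\tau)^{-n/2}\int_{\R^n}\varphi\,\Gamma\,dx .
\]

\section{Preliminaries}\label{sec:prelim}

\subsection{Problem setting}
By linear theory, a constraint flow is locally in $W^{2,1}_p$ for all $p<\infty$, and $Du$ is locally H\"older continuous. The derivatives $w_t$, $Dw$, $D^2w$ vanish a.e.\ on $\{w=0\}$. The chain rule and uniform convexity give
\begin{equation}\label{eq:w}
w_t-\Delta w=-f,\qquad f:=\Hess\rho_u(Du,Du)\chi_{\{w>0\}}\ge c\big(|Du|^2-|Dw|^2\big)\chi_{\{w>0\}}\ge0,
\end{equation}
where $c>0$ depends on $M$ and on an upper bound for $w$. The right side of \eqref{eq:flow} is a.e.\ orthogonal to $u_t$ and to $\p_iu$, so
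\begin{equation}\label{eq:cons}
\p_te_u+|u_t|^2=\ddiv(u_t\cdot Du),\qquad u_t\cdot\p_iu=\p_j(\p_iu\cdot\p_ju-e_u\delta_{ij}).
\end{equation}
Testing these with the Gaussian and its gradient gives Struwe's formula \cite{St}: for any center,
\begin{equation}\label{eq:struwe}
\frac{d}{dt}\big(\tau\G{|Du|^2}\big)=-2\tau\Big\langle\Big|u_t-\frac{(x-x_0)\cdot Du}{2\tau}\Big|^2\Big\rangle .
\end{equation}
For the distance part we define
\[
H=\G w,\qquad S=\G{w^2},\qquad V=S-H^2,\qquad N=\tau\G{|Dw|^2+wf}.
\]
By \eqref{eq:w} and the Gaussian Poincar\'e inequality,
\begin{equation}\label{eq:HS}
\frac{dH}{dt}=-\G f,\qquad \tau\frac{dS}{dt}=-2N,\qquad V\le2N .
\end{equation}

\subsection{Some basic lemmas}

\begin{lem}\label{lem:exist}
A locally uniform limit of constraint flows with uniformly bounded gradients is a constraint flow, and the gradients converge locally uniformly in the interior.

Every bounded Lipschitz $u_0\colon\R^n\to\overline M$ generates a unique constraint flow on a maximal interval $[0,T)$. It satisfies $w\le\sup\rho\circ u_0$, and $Du$ is unbounded if $T<\infty$. If $u_0\in p+W^{1,2}$, then $u(\cdot,t)\in p+W^{1,2}$ and $\int e_u(\cdot,t)+\int_0^t\!\int|u_t|^2=\int e_{u_0}$.
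\end{lem}

\begin{lem}[$\e$-regularity]\label{lem:eps}
There are $\e_1,C>0$, depending on $n$ and $M$, such that the following holds for constraint flows. If $\sigma^{2-n}\int_{B_\sigma(y)}|Du(\cdot,t)|^2\le\e\le\e_1$ for all $B_\sigma(y)\subset B_r(x_0)$ and $t\in[t_0-r^2,t_0]$, then $|Du|\le C\sqrt\e/r$ in $\overline{Q_{r/2}(x_0,t_0)}$.
\end{lem}

We say that $v$ \emph{vanishes to infinite order} at $z$ if $\sup_{Q_r(z)}|v|=O(r^k)$ for every $k$.

\begin{thm}[{\cite[Theorems 4.1 and 5.1]{ESS}}]\label{thm:ESS}
Let $v$ be a bounded vector-valued function on $\Omega\times(-\tau_0,0)$, of class $W^{2,1}_2$ on bounded subsets, with $|v_t-\Delta v|\le C(|v|+|Dv|)$.
\begin{enumerate}[(i)]
\item If $\Omega=B_r$ and $v$ vanishes to infinite order at $(0,0)$, then $v(\cdot,0)=0$ in $B_r$.
\item If $\Omega$ is a half-space and $v(\cdot,0)=0$, then $v\equiv0$.
\end{enumerate}
\end{thm}

\section{Ancient limits of Type I flows}\label{sec:ancient}

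Fix $K$. Call a sequence $v_j$ \emph{critical} if $v_j$ is a constraint flow on $(-T_j,0)$ with $T_j\to\infty$, satisfies \eqref{eq:typeI}, and has $\sup_{Q_2}|Dv_j|\ge\frac12$. By Lemma~\ref{lem:exist}, a subsequence converges to a constraint flow $v$ on $(-\infty,0)$ that satisfies \eqref{eq:typeI}. We call $v$ a \emph{critical limit}.

\begin{prop}\label{prop:ancient}
If $v$ is a critical limit, then $v(\cdot,-5)$ is not constant, and $v$ takes values in $\p M$.
\end{prop}

\begin{proof}
Suppose that $v(\cdot,-5)$ is constant. Let $B_\sigma(y)\subset B_3$, $\sigma\le1$ and $t\in[-5,0)$. By \eqref{eq:struwe} with center $(y,t+\sigma^2)$,
\[
\sigma^{2-n}\int_{B_\sigma(y)}|Dv_j(\cdot,t)|^2\le C\G{|Dv_j(\cdot,-5)|^2},
\]
where the Gaussian on the right has $\tau\le6$. The right side tends to zero uniformly, because $Dv_j(\cdot,-5)$ is bounded and tends to zero locally uniformly. Lemma~\ref{lem:eps} gives $\sup_{Q_2}|Dv_j|\to0$, a contradiction.

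Now take the center $(0,0)$. By \eqref{eq:struwe} and \eqref{eq:HS}, the quantities $\Theta:=\tau\G{|Dv|^2}$, $H$ and $S$ are nondecreasing in $\tau$. Since $S\le K^2$, we have $N\to0$ along a sequence $\tau\to\infty$. By \eqref{eq:w}, $w|Dv|^2\le C(|Dw|^2+wf)$. Hence, along this sequence,
\[
H\Theta\le\tau\G{w|Dv|^2}+K^2\G{|w-H|}\le CN+K^2\sqrt{2N}\to0 .
\]
By monotonicity $H\Theta\equiv0$. As $\Theta>0$ for $\tau\ge5$, we get $H=0$ for $\tau\ge5$, and then for all $\tau$.
\end{proof}

A critical limit is therefore a harmonic map flow into $\p M$. It is smooth for $t<0$, and smooth up to $t=0$ wherever $Dv$ is locally bounded. We will use the following consequence of Theorem~\ref{thm:ESS}(i).

\smallskip
\noindent(U) \emph{Let $v$ be smooth up to time $t_0\le0$ over a connected open set $\Omega$, and let $p\in\p M$. Suppose that $v-p$ vanishes to infinite order at a point of $\Omega\times\{t_0\}$, or that $v(\cdot,t_0)=p$ on a nonempty open subset of $\Omega$. Then $v(\cdot,t_0)=p$ in $\Omega$.}
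\smallskip

Indeed, on an open set where $v(\cdot,t_0)=p$, the equation forces all space and time derivatives of $v-p$ to vanish. So the set of points where they all vanish is nonempty, closed and open.

\begin{prop}\label{prop:finite}
If $v$ is a critical limit with $|Dv|\le1$ in $Q_1$, then $v-v(0,0)$ does not vanish to infinite order at $(0,0)$.
\end{prop}

\begin{proof}
Suppose that it does, and let $p=v(0,0)$. The function
\[
\ell(x):=\sup\{r\in[0,1]: r|Dv|\le1\text{ in }Q_r(x,0)\}
\]
is $1$-Lipschitz, and $\ell(0)=1$. By (U), $v(\cdot,0)=p$ on every ball $B_r$ on which $\ell>0$. If $\inf\ell>0$, then $Dv$ is bounded and $v(\cdot,0)\equiv p$. Theorem~\ref{thm:ESS}(ii) gives $v\equiv p$, contradicting Proposition~\ref{prop:ancient}.

So $\inf\ell=0$. Take $\ell_i\downarrow0$ with $\ell_i<\frac12$, and let $B_{R_i}$ be the largest ball centered at $0$ on which $\ell>\ell_i$. Then $\frac12\le R_i<\infty$, and $\ell(x_i)=\ell_i$ for some $x_i\in\p B_{R_i}$. The flows $v(x_i+\ell_ix,\ell_i^2t)$ form a critical sequence. Let $\tilde v$ be a limit.

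Since $R_i/\ell_i\to\infty$, the rescaled balls converge, along a subsequence, to a half-space $\Omega$. Over these balls the rescaled flows have gradient at most $1$ for $-1<t<0$, and they equal $p$ at $t=0$. Thus $D\tilde v$ is bounded in $\Omega\times(-\infty,0)$, and $\tilde v(\cdot,0)=p$ in $\Omega$. By Theorem~\ref{thm:ESS}(ii), $\tilde v(\cdot,-5)=p$ in a slightly smaller half-space. By (U) the same holds in $\R^n$, which again contradicts Proposition~\ref{prop:ancient}.
\end{proof}

\section{Regularity near the non-coincidence set}\label{sec:reg}

The next lemma plays the role that nondegeneracy has in \cite{FGKS1}. Its proof iterates the density argument of \cite[Section 7]{FGKS1}.

\begin{lem}\label{lem:ndeg}
Let $k\ge1$ be an integer and $d=k+\frac12$. There are $\theta\in(0,\frac14]$, $\kappa_0>0$ and $i_0\in\mathbb N$ with the following property. Let $v$ be a constraint flow on $[-1,0]$ with $w\le K$ and with $|Dv|\le1$ in $Q_1$. Put
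\[
r_i=\theta^i,\qquad a_i=\sup_{Q_{r_i}}|v-v(0,0)|,\qquad b_i=\sup_{Q_{r_i}}w .
\]
If for some $i\ge i_0$
\begin{equation}\label{eq:good}
a_i>0,\qquad r_l^{-d}a_l\le r_i^{-d}a_i\ \text{ for }1\le l\le i,\qquad b_i\le\kappa_0a_i^2,
\end{equation}
then $w(0,0)=0$.
\end{lem}

\begin{proof}
Polynomials $P$ of parabolic degree at most $k$ satisfy $\sup_{Q_1}|P|\le C_k\theta^{-k}\sup_{Q_\theta}|P|$. Fix $\theta\le\frac14$ with $C_k\theta^{1/2}<1$. It suffices to find $\kappa_0$ and $i_0$ such that \eqref{eq:good} implies
\begin{equation}\label{eq:step}
a_{i+1}\ge\theta^da_i,\qquad b_{i+1}\le\theta^{2d}b_i .
\end{equation}
Indeed, \eqref{eq:good} then holds for $i+1$, and by induction $b_i\to0$.

If there are no such constants, then \eqref{eq:step} fails along a sequence of flows and indices satisfying \eqref{eq:good}, with $i\to\infty$ and $b_i/a_i^2\to0$. Consider
\[
P_i(x,t)=a_i^{-1}\big(v(r_ix,r_i^2t)-v(0,0)\big),\qquad w_i(x,t)=w(r_ix,r_i^2t).
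\]
We have $|\p_tP_i-\Delta P_i|\le Cr_i|DP_i|$, and $\sup_{Q_r}|P_i|\le(r/\theta)^d$ for $1\le r\le\theta/r_i$. By interior estimates, a subsequence converges with its gradient, locally uniformly in $\R^n\times(-\infty,0]$, to a caloric map $P$. The growth bound makes $P$ a polynomial of parabolic degree at most $k$. Moreover $P(0,0)=0$ and $\sup_{Q_1}|P|=1$. Hence $\sup_{Q_\theta}|P|>\theta^d$, which gives the first inequality in \eqref{eq:step} for large $i$. Also $DP\not\equiv0$, so $DP\ne0$ a.e.

Test the rescaled equation \eqref{eq:w} with a cutoff function. Caccioppoli's inequality for the subsolution $w_i$ then gives
\[
a_i^2\iint_{Q_{1/2}\cap\{w_i>0\}}|DP_i|^2\le Cb_i+C\iint_{Q_{1/2}}|Dw_i|^2\le C(b_i+b_i^2)=o(a_i^2).
\]
Since $DP\neq0$ a.e., it follows that $|Q_{1/2}\cap\{w_i>0\}|\to0$. By the local maximum principle,
\[
b_{i+1}\le\sup_{Q_{1/4}}w_i\le C\|w_i\|_{L^2(Q_{1/2})}\le C\,|Q_{1/2}\cap\{w_i>0\}|^{1/2}\,b_i .
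\]
So \eqref{eq:step} holds for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}]
If the theorem fails, there are flows $u_j$ satisfying \eqref{eq:typeI} and points $(x_j,t_j)$, with $t_j>-\frac12$ and $u_j(x_j,t_j)\in M$, such that
\[
\sigma_j:=\sup\{r\le\tfrac12: r|Du_j|\le1\text{ in }Q_r(x_j,t_j)\}\to0 .
\]
The flows $v_j(x,t)=u_j(x_j+\sigma_jx,t_j+\sigma_j^2t)$ form a critical sequence, and $|Dv_j|\le1$ in $Q_1$. A subsequence converges to a critical limit $v$, uniformly on $\overline{Q_{1/2}}$. By Proposition~\ref{prop:ancient}, $\rho\circ v_j\to0$ uniformly there.

By Proposition~\ref{prop:finite}, there is $k\geq1$ such that $r^{-k}\sup_{Q_r}|v-v(0,0)|$ is unbounded as $r\to0$. With the constants of Lemma~\ref{lem:ndeg} for this $k$, the sequence $r_i^{-d}a_i$ associated with $v$ is unbounded. Fix $i\ge i_0$ at which it is positive and strictly larger than all its earlier terms. Then $v_j$ satisfies \eqref{eq:good} for large $j$. Hence $v_j(0,0)\in\p M$, contradicting $u_j(x_j,t_j)\in M$.
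\end{proof}

\section{Maps close to a bubble}\label{sec:static}

From now on $n=2$, $M=\{y\in\R^3:|y|>1\}$, and constants are absolute unless they carry a subscript $\eta$. This section contains two estimates that do not involve time.

We write a map $v$ with $1\le|v|\le2$ as $v=R\omega$, where $R=1+w$ and $|\omega|=1$. In this notation $f=R|D\omega|^2\chi_{\{w>0\}}$. Set
\[
J=\omega\cdot(\p_1\omega\times\p_2\omega),\qquad X_1=\omega\times\p_1\omega-\p_2\omega,\qquad X_2=\omega\times\p_2\omega+\p_1\omega .
\]
The degree of $\omega$ is $\frac1{4\pi}\int J$. The field $X=(X_1,X_2)$ satisfies
\begin{equation}\label{eq:X}
X_1\cdot\omega=0,\qquad X_2=-\omega\times X_1,
\end{equation}
and $|X_1|^2=|D\omega|^2-2J$. The \emph{excess density} is
\begin{equation}\label{eq:q}
q:=e_v-J=\tfrac12\big(|Dw|^2+(R^2-1)|D\omega|^2+|X_1|^2\big),\qquad 0\le q\le|Dv|^2 .
\end{equation}
A \emph{bubble} with center $a$ and scale $\lambda$ is a map $U=\mathcal RU_0((\cdot-a)/\lambda)$, where $\mathcal R\in SO(3)$ and $U_0$ is the degree one inverse stereographic projection. It satisfies
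\[
\p_2U=U\times\p_1U,\qquad |DU|^2=\frac{8\lambda^2}{(\lambda^2+|x-a|^2)^2}.
\]

\begin{thm}[{\cite[Theorem 2.4]{BMS}}]\label{thm:BMS}
If $\omega\colon\R^2\to\Ss^2$ has finite energy and degree one, there is a bubble $U$ with $\int|D(\omega-U)|^2\le C\big(\int|D\omega|^2-8\pi\big)$.
\end{thm}

\begin{lem}[Coercivity]\label{lem:coerc}
There is $\delta_*>0$ with the following property. If $\omega\colon\R^2\to\Ss^2$ has degree one and $\frac12\int|D\omega|^2\le4\pi+\delta_*$, then every field $X\in L^2$ satisfying \eqref{eq:X} obeys $\|X\|_{L^2}\le C\|\ddiv X\|_{\dot H^{-1}}$.
\end{lem}

\begin{proof}
Otherwise there are $\omega_j$ with energy tending to $4\pi$, and fields $X^j$ with $\|X^j\|_{L^2}=1$ and $\ddiv X^j\to0$ in $\dot H^{-1}$. The statement is invariant under translations, dilations and target rotations. By Theorem~\ref{thm:BMS} we may therefore assume $D\omega_j\to DU$ in $L^2$, with $U=U_0$. Since $|\omega_j|=|U|=1$, also $\omega_j\to U$ in $L^2_{\rm loc}$.

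By the Hodge decomposition, $X^j=(-\p_2\xi_j,\p_1\xi_j)+o(1)$ in $L^2$. By \eqref{eq:X}, $|X^j|^2=-2\omega_j\cdot(X^j_1\times X^j_2)$. Hence $\int\omega_j\cdot(\p_1\xi_j\times\p_2\xi_j)\to-\frac12$. Wente's inequality \cite{CLMS} states that
\[
\Big|\int\varphi\cdot(\p_1\xi\times\p_2\xi)\Big|\le C\|D\varphi\|_{L^2}\|D\xi\|_{L^2}^2
\]
for bounded $\varphi$. Choose $\varphi\in C_c^\infty$ with $D\varphi$ close to $DU$ in $L^2$. Then $|\int\varphi\cdot(\p_1\xi_j\times\p_2\xi_j)|\ge\frac14$ for large $j$. If $D\xi_j\rightharpoonup0$, this integral would tend to zero, by integration by parts and Rellich's theorem. So a subsequence of $X^j$ has a weak limit $X\ne0$. This limit is divergence free and satisfies \eqref{eq:X} with $\omega=U$.

Differentiating $\p_2U=U\times\p_1U$ and using \eqref{eq:X}, we get $X_1\cdot\p_{1i}U+X_2\cdot\p_{2i}U=0$. Therefore $\ddiv(X\cdot\p_iU)=0$ for $i=1,2$. With $g_i=X_1\cdot\p_iU$, these equations read $\p_1g_1+\p_2g_2=0$ and $\p_1g_2-\p_2g_1=0$. So $g_1,g_2$ are harmonic and in $L^2$, hence zero. As $\p_1U,\p_2U$ span the tangent plane, $X=0$, a contradiction.
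\end{proof}

The second estimate says that a very small bubble leaves no room for a distance part.

\begin{lem}[Neck estimate]\label{lem:neck}
For $\eta\in(0,1)$ there are $\e_\eta,C_\eta>0$ with the following property. Let $v\in W^{2,2}(B_1)$, $1\le|v|\le2$, solve $\Delta v+|Dv|^2v\chi_{\{w=0\}}=g$. Let $U$ be a bubble with center $0$ and scale $\lambda$. If
\[
\int_{B_1}\big(q+|D(\omega-U)|^2+|g|^2\big)\le\e^2,\qquad \e\le\e_\eta,\qquad \lambda\le\e^{1+\eta},
\]
then $\fint_{B_1}w\le C_\eta\e$.
\end{lem}

\begin{proof}
Put $r_0=\lambda/\e$, $y_0=\log r_0$ and $L=\log(1/\lambda)$. Then $r_0\le\min\{\e^\eta,\lambda^{\eta/2}\}$ and $|y_0|\le L$. The formula for $|DU|$ gives
\begin{equation}\label{eq:tail}
\int_{B_1\setminus B_{r_0}}|Dv|^2\le C\e^2,\qquad \int_{B_r}|x|^2|Dv|^2\le C(\lambda^2L+r^2\e^2)\quad(r\le1).
\end{equation}

\textbf{Step 1} (energy in the neck)\textbf{.} Write $x=e^{y}(\cos\alpha,\sin\alpha)$, and let a bar denote the mean in $\alpha$. Define
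\[
\mathsf a=\int|v_\alpha|^2d\alpha,\quad \mathsf b=\int|v_y|^2d\alpha,\quad \mathsf z=\int|v-\bar v|^2d\alpha\le\mathsf a,\quad \mathsf g=e^{2y}\!\int|g|^2d\alpha ,
\]
so that $\int\mathsf g\,dy\le\e^2$. Since $\Delta v\cdot\p_iv=g\cdot\p_iv$, Pohozaev's identity and \eqref{eq:tail} yield
\begin{equation}\label{eq:poho}
\mathsf b-\mathsf a=2\int_{B_{e^y}}g\cdot(x\cdot Dv)\le C\e^2(r_0\sqrt L+e^y).
\end{equation}
On a unit disc where $\|Dv\|_{L^2}$ is small, the inequality $|\Delta v|\le|Dv|^2+|g|$ bounds the interior oscillation of $v$ by $C(\|Dv\|_{L^2}+\|g\|_{L^2})$. This is the estimate of \cite{SU,DT}: for a cutoff $\varphi$, one absorbs $\|\varphi|Dv|^2\|_{L^{4/3}}\le\|Dv\|_{L^2}\|\varphi Dv\|_{L^4}$ in the $W^{2,4/3}$ bound. After scaling, it gives $|v-\bar v|\le C\e$ for $y\in[y_0+1,-1]$. On this interval, therefore,
\[
\tfrac12\mathsf z''\ge\mathsf a+\int(v-\bar v)\cdot(v_{yy}+v_{\alpha\alpha})\,d\alpha\ge\tfrac34\mathsf a-C\e(\mathsf a+\mathsf b)-e^{2y}\mathsf g .
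\]
By \eqref{eq:poho}, $\mathsf z''\ge\mathsf a-C\e^2(r_0\sqrt L+e^y)-2e^{2y}\mathsf g$.

Fix $y_1\in[y_0+2,-3]$. Test this inequality with $\varphi=\chi(y)e^{-|y-y_1|/2}$, where $\chi$ is a cutoff supported in $[y_0+1,-1]$ and equal to $1$ on $[y_0+2,-2]$. Where $\chi=1$ we have $\varphi''\le\varphi/4$ as measures, and this term is absorbed because $\mathsf z\le\mathsf a$. The two end intervals are controlled by \eqref{eq:tail}. Using \eqref{eq:poho} once more, we find
\begin{equation}\label{eq:decay}
\int_{y_1}^{y_1+1}\mathsf b\,dy\le C\e^2\big(e^{y_1/2}+e^{(y_0-y_1)/2}+r_0\sqrt L\big).
\end{equation}

\textbf{Step 2} (the mean of $w$)\textbf{.} We have $|\bar w'|\le\sqrt{\mathsf b}$. Since $r_0\le\lambda^{\eta/2}$, any positive power of $r_0$ times any power of $L$ is at most $C_\eta$. Thus \eqref{eq:decay} gives a point $y_*\in[y_0/2,y_0/2+1]$ with $\bar w'(y_*)\le C_\eta\e/L$. Summing \eqref{eq:decay} over unit intervals, we also get $\bar w(-3)\le\bar w(y_*)+C_\eta\e$.

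Next, $\Delta w=f+g\cdot\omega\ge-|g|$ and $2\pi\bar w'(y)=\int_{B_{e^y}}\Delta w$. Hence, for $y\le y_*$,
\[
\bar w'(y)\le\bar w'(y_*)+C\e e^{y_*}\le C_\eta\e/L .
\]
Finally, $\int_{B_1}w|DU|^2\le C\e^2$ by \eqref{eq:q}. So $\bar w\le C\e^2$ at some $y\in[\log\lambda,\log2\lambda]$. Integrating from there gives $\bar w(-3)\le C_\eta\e$. As $\|Dw\|_{L^2}\le C\e$, the trace and Poincar\'e inequalities finish the proof.
\end{proof}

\section{Formation of the singularity}\label{sec:form}

Let $u$ be the flow in Theorem~\ref{thm:II}, and put $\delta=\kappa h^2$. The constant $\kappa$ will be decreased finitely many times. We have $1\le|u|\le2$. We first show that the excess obeys a local monotonicity formula with some room to spare.

\begin{lem}\label{lem:excess}
The degree of $\omega$ is preserved, $\int q\,dx\le\delta$, and $\int_0^T\!\int|u_t|^2\le\delta$. If $\vartheta(t)>0$ is affine with $\vartheta'\le-\frac34$, and $\Gamma_\vartheta=\exp(-|x|^2/4\vartheta)$, then
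\[
\frac d{dt}\int q\,\Gamma_\vartheta\le-\int\Big(\frac{|u_t|^2}5+\frac{q|x|^2}{32\vartheta^2}\Big)\Gamma_\vartheta .
\]
\end{lem}

\begin{proof}
Any three tangent vectors to $\Ss^2$ are linearly dependent. Hence, for smooth $\omega$ and then by approximation,
\[
\p_tJ=\p_1\big(\omega_t\cdot(\p_1\omega-X_2)\big)+\p_2\big(\omega_t\cdot(\p_2\omega+X_1)\big).
\]
Together with the energy identity, this gives the first assertions. Subtracting it from \eqref{eq:cons}, we get
\[
\p_tq+|u_t|^2=\ddiv\mathcal P,\qquad \mathcal P=w_tDw+\omega_t\cdot\big((R^2-1)D\omega+(X_2,-X_1)\big).
\]
The vectors $X_1,X_2$ are orthogonal and of equal length. So the component of the last bracket in any direction has length at most
\[
(R^2-1)|D\omega|+|X_1|\le R\big((R^2-1)|D\omega|^2+|X_1|^2\big)^{1/2}.
\]
As $|u_t|^2=w_t^2+R^2|\omega_t|^2$, it follows that $|\mathcal P|\le|u_t|\sqrt{2q}$. With $b=\sqrt q\,|x|/2\vartheta$, we obtain
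\[
\frac d{dt}\int q\,\Gamma_\vartheta\le\int\big(-|u_t|^2+\sqrt2\,|u_t|b-\tfrac34b^2\big)\Gamma_\vartheta .
\]
It remains to use $\sqrt2\,|u_t|b\le\frac45|u_t|^2+\frac58b^2$.
\end{proof}

\begin{prop}
The maximal time $T$ is finite.
\end{prop}

\begin{proof}
Suppose $T=\infty$. Since $u_t\in L^2(\R^2\times(0,\infty))$, we have $\|u(\cdot,t)-p\|_{L^2}=o(\sqrt t)$. Moreover, there are times $t_j\to\infty$ at which $u\in W^{2,2}_{\rm loc}$, the equation holds, and $t_j\|u_t\|_{L^2}^2\to0$.

Theorem~\ref{thm:BMS} gives bubbles $U_j$, with centers $a_j$ and scales $\lambda_j$, such that $\|D(\omega-U_j)\|^2_{L^2}\le C\delta$ at time $t_j$. In $L^2(B_{\lambda_j}(a_j))$, the distance from $U_j$ to the constants is $c\lambda_j$. By Poincar\'e's inequality, the distance from $\omega-U_j$ to the constants is at most $C\lambda_j\sqrt\delta$. Therefore
\[
\lambda_j\le C\big\|\omega-p/|p|\big\|_{L^2}\le C\|u-p\|_{L^2}=o(\sqrt{t_j}).
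\]
Rescale $B_{\sqrt{t_j}}(a_j)$ to $B_1$. For large $j$, Lemma~\ref{lem:neck} applies with $\eta=\frac12$ and $\e^2=C\delta$. It bounds the mean of $w$ by $C\sqrt\kappa\,h$. But this mean tends to $h$, a contradiction for small $\kappa$.
\end{proof}

With center $(y,T+1)$, the quantity $\int e_u\Gamma$ is nonincreasing in $t$, and its initial value tends to zero as $|y|\to\infty$. By Lemma~\ref{lem:eps}, $Du$ stays bounded outside a large disc. So there is a singular point, which we take to be $x_0=0$.

From now on the center is $(0,T)$, $s=\log(T/\tau)\in[0,\infty)$, and a prime denotes $d/ds$. Define
\[
\Phi=\int q\,\Gamma,\qquad \Psi=\int e_u\Gamma-4\pi,\qquad W=\Phi+\Psi,\qquad I=\int\Big(\tau|u_t|^2+\frac{|x|^2}\tau|Du|^2\Big)\Gamma .
\]
These quantities, like $H,S,V,N$, are invariant under parabolic scaling. When we argue at a single time, we rescale so that $\tau=1$. Statements involving $I$ or derivatives in $s$ hold for a.e.\ $s$.

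\begin{prop}\label{prop:loj}
We have $\Psi\ge0$, and for absolute constants $c_0,C_0>0$,
\begin{equation}\label{eq:loj}
W'\le-c_0(W+I)+C_0N .
\end{equation}
Moreover $\int e_u(1-\Gamma)\le\delta$, the origin is the only singular point, and $T\ge c/\delta$.
\end{prop}

\begin{proof}
\textbf{Step 1} (dissipation)\textbf{.} For a unit vector $\mathsf n$ we have $\mathsf n\cdot X=\omega\times\p_{\mathsf n}\omega-\p_{\mathsf n^\perp}\omega$. Hence $|x|^2|Du|^2\le C(|x\cdot Du|^2+|x|^2q)$. Adding \eqref{eq:struwe} to Lemma~\ref{lem:excess} with $\vartheta=\tau$, we obtain
\begin{equation}\label{eq:diss}
W'\le-cI .
\end{equation}
In particular $\int_0^\infty I\,ds<\infty$.

\textbf{Step 2} (quantization of area)\textbf{.} Let $\tau=1$, and suppose that $I$ is small. Choose $r\in[2,3]$ with $\int_{\p B_r}|D\omega|^2\le CI$. Then $\omega(\p B_r)$ lies in a small cap. Extend $\omega|_{\p B_r}$ outside $B_r$ as a bounded harmonic function and project to $\Ss^2$. This gives a map $\tilde\omega$, equal to $\omega$ in $B_r$, with
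\begin{equation}\label{eq:ext}
\int_{\R^2\setminus B_r}|D\tilde\omega|^2\le CI,\qquad \Big|\int J\,\Gamma-4\pi\deg\tilde\omega\Big|\le CI .
\end{equation}
For the second bound, note that $|\Gamma-\chi_{B_r}|\le C|x|^2\Gamma$. Thus $\dist(\int J\Gamma,4\pi\Z)\le CI$, and this is trivial when $I$ is not small. Since $\int J\Gamma\le5\pi$, it follows that
\begin{equation}\label{eq:Psi}
\Psi\le\Phi+CI .
\end{equation}

\textbf{Step 3} (the sign of $\Psi$)\textbf{.} By \eqref{eq:struwe}, $\int e_u\Gamma$ decreases to a limit $\Theta$. We claim that $\Theta\ge\e_1/4$. Otherwise $\int e_u\Gamma<\e_1/4$ at some time, and the same holds there with center $(0,T+r^2)$ for small $r$. By monotonicity $\int_{B_r}|Du|^2\le\e_1$ for $t\in(T-r^2,T)$. Lemma~\ref{lem:eps} then shows that the origin is not singular.

Along times with $I\to0$, Step 2 gives $\dist(\Theta-\Phi,4\pi\Z)\to0$. Since $0\le\Phi\le\delta<\e_1/4$, we get $\Theta\ge4\pi$. So $\Psi\ge0$, and hence $\int e_u(1-\Gamma)\le\delta$. By Lemma~\ref{lem:eps} there is no other singular point. At $t=0$, the bound $|Du_0|\le4$ leaves energy at least $2\pi$ outside $B_{1/2}$. Thus $2\pi(1-e^{-1/(16T)})\le\delta$, which gives $T\ge c/\delta$.

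\textbf{Step 4} (\L ojasiewicz inequality)\textbf{.} Let $\tau=1$. The field
\[
Y:=X+(R^2-1)\,\omega\times D\omega=u\times Du+(-\p_2\omega,\p_1\omega)
\]
satisfies $\ddiv Y=u\times u_t$. Take a cutoff $\psi$ with $\chi_{B_1}\le\psi\le\chi_{B_2}$. The function $\ddiv(\psi Y)=\psi\,u\times u_t+D\psi\cdot Y$ has mean zero, is supported in $\overline{B_2}$, and has $L^2$ norm at most $C\sqrt I$. So its $\dot H^{-1}$ norm is at most $C\sqrt I$. Also $\|\psi(Y-X)\|_{L^2}^2\le CN$. Lemma~\ref{lem:coerc}, applied to $\psi X$, gives $\int_{B_1}|X|^2\le C(I+N)$.

The other terms of $q$ in \eqref{eq:q} contribute at most $CN$ to $\Phi$, and the region $|x|>1$ contributes at most $I$. Hence $\Phi\le C(I+N)$. By \eqref{eq:Psi}, $W\le C(I+N)$. With \eqref{eq:diss}, this proves \eqref{eq:loj}.
\end{proof}

\section{Decay of the distance part}\label{sec:rate}

By \eqref{eq:data} and the bound $T\ge c/\delta$, at $s=0$ we have $\G{(w-h)^2}\le1/(4\pi T)\le C\kappa h^2$. Therefore
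\begin{equation}\label{eq:init}
h^2/4\le S(0)\le4h^2,\qquad V(0)+W(0)\le C\kappa S(0).
\end{equation}
The function $S$ is nonincreasing. It is positive because $w-h\in L^2$. The aim of this section is the following result.

\begin{prop}\label{prop:rate}
There is a positive nonincreasing function $\mu(s)\le C/|\log\kappa|$, tending to zero as $s\to\infty$, such that
\begin{equation}\label{eq:mu}
\frac{V+W}{S}(s)+\int_s^{s+1}\frac{N+I}{S}\le\mu(s).
\end{equation}
Moreover $\log(1/S)=(1+o(1))\sqrt{8s}$, and $|\Lambda(t)|\ge\tau S^{1/2+o(1)}$ as $s\to\infty$ along a set of density one.
\end{prop}

The proof rests on two capacity estimates, one from above and one from below.

\begin{lem}\label{lem:upper}
For $\eta\in(0,\frac1{20}]$ there are $c_\eta,S_\eta>0$ such that, when $S\le S_\eta$, the function $Z_\eta=V+\eta W/C_0$ satisfies
\[
Z_\eta'\le-(1-2\eta)N-c_\eta(Z_\eta+I)+\beta S,\qquad \beta:=\frac{2+30\eta}{\log(1/S)} .
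\]
\end{lem}

\begin{proof}
Let $\tau=1$. Put $r_1=S^{1/4-\eta}$, $r_2=S^\eta$ and $L=\log(r_2/r_1)=(\frac14-2\eta)\log(1/S)$. Let $\zeta$ equal $1$ in $B_{r_1}$, vanish outside $B_{r_2}$, and be affine in $\log|x|$ in between. Then $\int|D\zeta|^2=2\pi/L$. Since $f\le|Du|^2$, equation \eqref{eq:w} gives
\begin{align*}
4\pi\G f\le\int f\zeta+\frac{I}{r_1^2}&=-\int Dw\cdot D\zeta-\int w_t\zeta+\frac I{r_1^2}\\
&\le\Big(4\pi e^{r_2^2/4}N\cdot\frac{2\pi}L\Big)^{1/2}+Cr_2\sqrt I+\frac I{r_1^2}.
\end{align*}
Multiply by $H\le\sqrt S$ and use Young's inequality. For small $S$ we get
\[
2H\G f\le N+\frac{e^{r_2^2/4}}{2L}S+CS^\eta(S+I)\le N+\beta S+CS^\eta I .
\]
By \eqref{eq:HS}, $V'=-2N+2H\G f\le-N+\beta S+CS^\eta I$. Add $\eta/C_0$ times \eqref{eq:loj}, and use $\eta N\ge\eta V/2$. The term $CS^\eta I$ is absorbed when $S$ is small.
\end{proof}

\begin{lem}\label{lem:lower}
For $\eta\in(0,\frac1{20}]$ there are $\theta_\eta,S_\eta>0$ such that, if $S\le S_\eta$ and $N+\Phi+I\le\theta_\eta S$, then
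\[
N\ge\frac{(2-18\eta)S}{\log(1/S)},\qquad |\Lambda(t)|\ge\tau S^{1/2+2\eta}.
\]
\end{lem}

\begin{proof}
Let $\tau=1$. We take $\theta=\theta_\eta$ small, and then $S_\eta$ small depending on $\theta$. Since $\Psi\ge0$, we have $4\pi-\Phi\le\int J\Gamma\le5\pi$. So the map $\tilde\omega$ in \eqref{eq:ext} has degree one, and $\int|D\tilde\omega|^2-8\pi\le C(\Phi+I)$. Theorem~\ref{thm:BMS} gives a bubble $U$, with center $a$ and scale $\lambda$, such that $\int|D(\tilde\omega-U)|^2\le C\theta S$. Then
\[
c\min\{\lambda^2+|a|^2,1\}\le\int\min\{|x|^2,1\}|DU|^2\le C\theta S ,
\]
so $\lambda+|a|\le C\sqrt{\theta S}$ and $B_1(a)\subset B_2$. From $V\le2N\le2\theta S$ we get
\begin{equation}\label{eq:wH}
\|w-\sqrt S\|_{W^{1,2}(B_2)}\le C\sqrt{\theta S}.
\end{equation}
Apply Lemma~\ref{lem:neck} in $B_1(a)$, with $g=u_t$ and $\e^2=C\theta S$. For small $\theta$ its conclusion contradicts \eqref{eq:wH}. Hence $\lambda>\e^{1+\eta}\ge S^{1/2+\eta}$.

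Put $r_1=\lambda S^{-1/4}$, so that $S^{1/4+\eta}\le r_1\le S^{1/4}$. On the annulus $A=B_{2r_1}(a)\setminus B_{r_1}(a)$ we have $|DU|^2\ge c\sqrt S/r_1^2$. On the other hand,
\[
\int_Aw|DU|^2\le CN+C\int_A|D(\omega-U)|^2\le C\theta S .
\]
So the mean of $w$ is at most $\eta\sqrt S$ on some circle $\p B_r(a)\subset\overline A$. By \eqref{eq:wH}, it is at least $(1-\eta)\sqrt S$ on $\p B_\eta(a)$. Since $\Gamma\ge1-\eta$ on $B_\eta(a)$, the capacity of the annulus between these circles gives
\[
4\pi N\ge(1-\eta)\frac{2\pi(1-2\eta)^2S}{(\frac14+\eta)\log(1/S)}.
\]
This implies the first claim.

Testing \eqref{eq:w} with a fixed cutoff gives $\int_{B_2}f\le C\sqrt{\theta S}$. Hence $\int_{A\setminus\Lambda(t)}|DU|^2\le C\sqrt{\theta S}$. For small $\theta$, this forces $\Lambda(t)$ to cover half of $A$. So $|\Lambda(t)|\ge r_1^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
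First take $\eta=\frac1{20}$. For small $\kappa$, we have $S\le S_\eta$ at all times. Put $z=Z_\eta/S$. As long as $z\le\frac14$, Lemma~\ref{lem:upper} and $S'=-2N$ give
\[
z'=\frac{Z_\eta'}S+\frac{2zN}S\le-c\Big(z+\frac{N+I}S\Big)+\beta .
\]
By \eqref{eq:init}, $z(0)\le C\kappa$ and $\beta\le C/|\log\kappa|$. So $z\le C/|\log\kappa|<\frac14$ for all $s$. Integrating the same inequality over $[s,s+1]$ gives \eqref{eq:mu}. If $S\to0$, then $\beta\to0$ and $z\to0$, so we may take $\mu\to0$.

To see that $S\to0$, note that $\int_0^\infty N\,ds<\infty$. By \eqref{eq:loj}, also $\int_0^\infty(W+I)\,ds<\infty$. Thus $N+\Phi+I\to0$ along a sequence of times. If $S$ had a positive limit, this would contradict Lemma~\ref{lem:lower}.

Now let $\eta\in(0,\frac1{20}]$ be arbitrary, and set $\tilde S=S-2Z_\eta/(1-2\eta)$. By \eqref{eq:mu}, $\tilde S=(1+o(1))S$. By Lemma~\ref{lem:upper}, $\tilde S'\ge-2\beta S/(1-2\eta)$ for large $s$. Hence
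\[
\big(\log^2\tilde S\big)'\le(1+o(1))\frac{8+120\eta}{1-2\eta}.
\]
Letting $\eta\to0$, we obtain $\limsup s^{-1}\log^2S\le8$.

For the opposite bound, let $\mathcal G$ be the set of $s$ at which $N+I\le\sqrt{\mu(\lfloor s\rfloor)}\,S$. It has density one, by \eqref{eq:mu} and Chebyshev's inequality. Since $\Phi\le W\le\mu S$, Lemma~\ref{lem:lower} applies, for each $\eta$, at all large $s\in\mathcal G$. This gives the bound on $|\Lambda(t)|$. It also shows that
\[
\big(\log^2S\big)'=\frac{4N\log(1/S)}{S}\ge8-72\eta
\]
at these times. Elsewhere this derivative is nonnegative. So $\liminf s^{-1}\log^2S\ge8$.
\end{proof}

\section{Collapse of the coincidence set}\label{sec:collapse}

It remains to turn the Gaussian averages into pointwise bounds.

\begin{proof}[Proof of Theorem \ref{thm:II}]
Away from the origin $Du$ is locally bounded up to time $T$. So $u(\cdot,T)$ exists in $C^1_{\rm loc}(\R^2\setminus\{0\})$.

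\textbf{Step 1} (far from the origin)\textbf{.} Let $|x|^2\ge T/6$ and $t\ge T/2$. Since $\int e_u(1-\Gamma)\le\delta$, the energy in $B_{\sqrt T/5}(x)$ is at most $C\delta$ at all times. By Lemma~\ref{lem:eps}, $|Dw|\le C\sqrt{\delta/T}$ in $B_{\sqrt T/10}(x)$. Also $\|w(\cdot,t)-h\|_{L^2}\le1+\sqrt{T\delta}\le C\sqrt{T\delta}$. These two bounds give $|w(x,t)-h|\le C\sqrt\delta\le h/2$.

\textbf{Step 2} (the parabolic scale)\textbf{.} Let $0<r^2\le T/6$. In Steps 2 and 3, $S$ and $\mu$ denote the values at $s=\log(T/6r^2)$. By \eqref{eq:mu} there is $s_0\in[s,s+1]$ with $I(s_0)\le\mu S$. The corresponding time $t_0=T-\tau_0$ has $2r^2\le\tau_0\le6r^2$.

Apply Lemma~\ref{lem:excess} with $\vartheta(t)=\tau_0-\frac34(t-t_0)$. This function stays above $\tau_0/4$ until time $T$, so
\begin{equation}\label{eq:ut}
\int_{t_0}^T\!\!\int_{B_{2r}}|u_t|^2\le C\Phi(s_0)\le C\mu S .
\end{equation}
For $\sigma\le r$, let $\psi$ be a cutoff supported in $B_{2\sigma}\setminus B_{\sigma/4}$ and equal to $1$ on $B_{3\sigma/2}\setminus B_{\sigma/2}$. At time $t_0$ we have $\int e_u\psi^2\le C(r/\sigma)^2I(s_0)$. By \eqref{eq:cons},
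\[
\frac d{dt}\int e_u\psi^2\le\frac C\sigma\|u_t\|_{L^2(B_{2r})}\Big(\int e_u\psi^2\Big)^{1/2}.
\]
With \eqref{eq:ut}, this gives $\int e_u\psi^2\le C(r/\sigma)^2\mu S$ on $[t_0,T)$. For $\sigma\ge r\sqrt S$ the right side is small, and Lemma~\ref{lem:eps} yields
\begin{equation}\label{eq:grad}
|Du(\cdot,t)|\le\frac{Cr\sqrt{\mu S}}{|x|^2}\quad\text{in }B_{|x|/4}(x),\qquad\text{for }r\sqrt S\le|x|\le r,\quad T-r^2\le t<T .
\end{equation}
By \eqref{eq:mu} and $S'=-2N$, we have $H(s_0)=(1+O(\mu))\sqrt S$ and $V(s_0)\le\mu S$. Together with \eqref{eq:ut}, this gives $\|w(\cdot,t)-\sqrt S\|_{L^2(B_{2r})}\le Cr\sqrt{\mu S}$ on $[t_0,T)$. Combining it with \eqref{eq:grad},
\begin{equation}\label{eq:point}
w(x,t)=\big(1+O(\sqrt\mu)\big)\sqrt S\ge\tfrac12\sqrt S\qquad\text{for }|x|=r,\quad T-r^2\le t\le T .
\end{equation}
Since $s=2|\log r|+O(1)$, assertion (i) follows from Step 1, \eqref{eq:point} and Proposition~\ref{prop:rate}.

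\textbf{Step 3} (a barrier)\textbf{.} Fix $\eta\in(0,\frac1{20}]$, let $r$ be small, and rescale so that $r=1$ and $T=0$. Put $\sigma_0=S^{1/4-\eta}$. By \eqref{eq:grad}, $f\le C_1S|x|^{-4}$ in the cylinder $\{\sigma_0<|x|<1\}\times(-1,0)$.

Let $G$ be the bounded caloric function in $Q_1$ with initial value $0$ and lateral value $1$. It is radial and nondecreasing in $|x|$, and $G\ge c$ for $t\ge-\frac12$. Define
\[
\underline w=\frac{\sqrt S}2\,G\,\frac{\log(|x|/\sigma_0)}{\log(1/\sigma_0)}-C_1S\big(\sigma_0^{-2}-|x|^{-2}\big).
\]
The first term is subcaloric, because $x\cdot DG\ge0$. So $\underline w_t-\Delta\underline w\le-4C_1S|x|^{-4}\le-f$. By \eqref{eq:point}, $\underline w\le w$ on the parabolic boundary of the cylinder, and hence inside it. For $2\sigma_0\le|x|\le1$ and $t\ge-\frac12$, we conclude that
\[
w\ge\frac{c\sqrt S}{\log(1/S)}-C_1S^{1/2+2\eta}>0 .
\]

Return to the original variables, and for $t$ near $T$ take $r=\sqrt{2\tau}$. By Steps 1 and 2, $w(x,t)>0$ for $|x|\ge r$. By the barrier, $\Lambda(t)$ lies in the disc of radius $2rS^{1/4-\eta}$. Proposition~\ref{prop:rate} gives $S^{1/4}=\exp(-(1+o(1))\sqrt{|\log\tau|/2})$, and $\eta$ is arbitrary. This proves (ii). Assertion (iii) follows from (ii) and the lower bound in Proposition~\ref{prop:rate}.

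Finally, by (ii) and (iii), $\p\Lambda(t)$ is nonempty along a sequence of times and converges to the origin. If $Du$ were bounded on $\{w>0\}$, then $w(\cdot,T)$ would be Lipschitz, which contradicts (i).
\end{proof}

\appendix
\section{Proofs of the basic lemmas}

\begin{proof}[Proof of Lemma \ref{lem:exist}]
Along a sequence as in the first statement, the right sides of \eqref{eq:flow} are bounded. So the flows are locally bounded in $W^{2,1}_p$, and their gradients converge locally uniformly. The limit solves $u_t-\Delta u=b\,\nu_u$ for a bounded function $b$ that vanishes on $\{w>0\}$. Since $w_t=\Delta w=0$ a.e.\ on $\{w=0\}$, the chain rule gives $b=\Hess\rho_u(Du,Du)$ there.

For existence, replace the characteristic function in \eqref{eq:flow} by $\beta_j(\rho\circ u)$. Here $\beta_j$ is smooth, $0\le\beta_j\le1$, $\beta_j=1$ on $(-\infty,0]$ and $\beta_j=0$ on $[1/j,\infty)$. This semilinear system is locally solvable in $W^{1,\infty}$. Its solutions satisfy
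\[
w_t-\Delta w=-(1-\beta_j(w))\Hess\rho_u(Du,Du),
\]
so $0\le w\le\sup\rho\circ u_0$ by the maximum principle. The nonlinearity is bounded by $C|Du|^2$, uniformly in $j$. By Duhamel's formula, $|Du|\le2\|Du_0\|_{L^\infty}$ up to time $c\|Du_0\|_{L^\infty}^{-2}$. We pass to the limit as above and iterate.

If $u_0\in p+W^{1,2}$, Duhamel's formula also bounds $u-p$ in $W^{1,2}$. The right side of \eqref{eq:flow} is then in $L^2$, so $u_t$ and $D^2u$ are in $L^2$ on compact time intervals. The energy identity follows from \eqref{eq:cons}.

For uniqueness, the obstacle satisfies a uniform interior ball condition. Hence $\nu_y\cdot(y-y')\le C|y-y'|^2$ for $y\in\p M$ and $y'\in\overline M$. Two constraint flows therefore satisfy $(\p_t-\Delta)|u-v|^2\le C|u-v|^2$ on compact time intervals, and the maximum principle applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:eps}]
We use the standard point selection argument; see \cite{St}. Let $r=1$ and $(x_0,t_0)=(0,0)$. Let $A$ be the maximum of $\sigma|Du(z)|$ over $\sigma\in[0,1]$ and $z\in\overline{Q_{1-\sigma}}$. Suppose that $A>0$ and that it is attained at $(\sigma,z)$. Rescale the cylinder at $z$ of radius $\min\{\sigma/2,1/|Du(z)|\}$ to $Q_1$.

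The new flow $v$ has $|Dv(0,0)|=A':=\min\{A/2,1\}$. It satisfies $|Dv|\le2A'$ and $|v_t-\Delta v|\le CA'$ in $Q_1$. So $Dv$ is H\"older continuous in $Q_{1/2}$, with seminorm at most $CA'$. This gives $cA'^2\le\int_{B_1}|Dv(\cdot,0)|^2\le\e$. For small $\e_1$ it follows that $A'=A/2\le C\sqrt\e$.
\end{proof}

\end{document}
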